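# Toric ideals of matroids are generated in logarithmic degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** White conjectured in 1980 that the toric ideal of every matroid is generated by quadrics. The best known general bound on the degrees of the generators is linear in the rank. We prove that the toric ideal of a matroid of rank $r\ge 2$ is generated in degree at most $4\log_2 r$. We also prove Lasoń's common-basis conjecture for $k\ge 4\log_2 r$ bases, where the previous threshold was linear in $r$.

## 1. Introduction

Let $M$ be a matroid of rank $r$ on a finite set $E$, and let $\Bbbk$ be a field. The *toric ideal* $I_M$ is the kernel of
$$\Bbbk[y_B: B\text{ a basis of }M]\to \Bbbk[t,x_e:e\in E],\qquad y_B\mapsto t\prod_{e\in B}x_e .$$
White [Wh80] conjectured that $I_M$ is generated by quadrics. Herzog and Hibi [HH] extended the conjecture to polymatroids. As an approach to White's problem, Lasoń [La, §2] proposed the following statement.

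**Common-basis conjecture for $k$.** Let $|E|=kr+1$, and suppose that $E-x$ and $E-y$ can each be partitioned into $k$ bases. Then there are such partitions with a basis in common.

### Previous results

Two strengthenings of White's conjecture are false: generation by symmetric exchanges [Lar], and the existence of a quadratic Gröbner basis [BCLLM, DFMR]. Quadratic generation itself is open. It is known up to saturation [LM], and for several classes. These include graphic matroids [Bl], strongly base orderable matroids [LM], and regular matroids, split matroids and matroids of rank at most five [Er].

Put $d=\min(r,|E|-r)$. The bounds for arbitrary matroids are as follows.

| | Degree of generators of $I_M$ | A common basis exists when |
|---|---|---|
| Lasoń [La] | $\le (r+3)!$ | $k\ge 2^{r-1}+1$ |
| Ercan [Er, Thms. 10.4, 12.1] | $\le \max(2,d)$ | $3k\ge 2r$, or $k\ge5$ and $3k\ge 2r-2$ |
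| This paper | $\le 4\lfloor\log_2 d\rfloor$ | $k\ge 4\lfloor\log_2 r\rfloor$ |

Ercan also shows that the common-basis conjecture fails for $k=2$, and that reverse lexicographic Gröbner bases of $I_M$ can require degree $\binom{d+1}2$.

### New results

**Theorem A.** If $d\ge2$, then $I_M$ is generated in degree at most $4\lfloor\log_2 d\rfloor$.

For $d\le1$ the ideal is zero.

**Theorem B.** Let $r\ge2$ and $|E|=kr+1$. If $E-x$ and $E-y$ can each be partitioned into $k$ bases, then there are such partitions that differ in at most $4\lfloor\log_2 r\rfloor-1$ bases. In particular, the common-basis conjecture holds for $k\ge4\lfloor\log_2r\rfloor$.

A *lattice generalized permutohedron* is a lattice polytope whose edges are parallel to vectors $\mathbf e_i-\mathbf e_j$. Base polytopes of discrete polymatroids are examples. The toric ideal of such a polytope has one variable for each lattice point.

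**Corollary C.** Let $Q$ be a lattice generalized permutohedron of dimension $n\ge2$. Its toric ideal is generated in degree at most $4\lfloor\log_2n\rfloor$. The toric ideal of $\ell Q$ is generated by quadrics for every integer $\ell\ge2\lfloor\log_2n\rfloor$.

We do not prove White's conjecture, or a degree bound independent of the rank. We do reduce the latter to a single case of the common-basis conjecture.

**Theorem D.** If the common-basis conjecture holds for one value $k_0$, for all matroids, then every $I_M$ is generated in degree at most $k_0$.

Lasoń's corresponding implication [La, §2] assumes the conjecture for all $k\ge k_0$, together with a second conjecture on the connectivity of complementary basis graphs.

### The method

Agarwal, Pryhuber and Thomas [APT] prove that the multiview ideal of cameras with distinct foci is generated by equations involving at most three cameras. Their key observation is that coordinate changes made *independently in each camera* respect the relevant ideals, although they do not respect the individual generators. All cameras can therefore be put into a convenient form at once.

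Tuples of bases have a similar property. A chain of tight sets cuts a tuple into layers, which play the role of the cameras. The bases can be rearranged and relabelled independently in each layer. This changes the corresponding monomial but not its image under the toric map. Exchanges needed in many different layers can thus be placed in the same few bases. The main work is to handle a layer that carries more than half of the rank (Section 5).

Exchange digraphs come from the matroid partition algorithm [Sch], and splitting along tight sets is standard (see [La, Er]). Connecting monomials through common variables is the approach of [Bl].

## 2. Exchange digraphs and layers

Let $\rho$ be the rank function of $M$. We identify a basis with its indicator vector and write $x(X)=\sum_{e\in X}x_e$. The base polytope is
$$P=\{x\in\mathbb R^E: x(X)\le\rho(X)\text{ for all }X\subseteq E,\ x(E)=r\}.$$
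We use two classical theorems of Edmonds [Ed, Sch]; for the first, see also [Wh77].

* **(E1)** Every integer point of $kP$ is a sum of $k$ bases.
* **(E2)** The intersection of two integral base polytopes of submodular functions has integer vertices. In particular, so does $P\cap(u-\ell P)$ for $u\in\mathbb Z^E$ and any positive integer $\ell$.

Fix a tuple of bases $(B_1,\dots,B_k)$, not necessarily disjoint. We call the indices $j\in[k]$ *colours*. Draw an arc $e\to f$ of colour $j$ whenever $e\notin B_j$, $f\in B_j$ and $B_j-f+e$ is a basis.

For a nonempty set $T$ of colours, let $D_T$ be the digraph on $E$ formed by the arcs with colours in $T$, and let $D_T[Z]$ be its induced subgraph on $Z$. Put $u_T=\sum_{j\in T}B_j$. Write $p\leadsto_T q$ if $D_T$ has a path from $p$ to $q$, possibly of length zero. For a set $Z$, write $p\leadsto_T Z$ if $p\leadsto_T q$ for some $q\in Z$. A set is *$T$-closed* if no arc of $D_T$ leaves it.

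**Lemma 1.**

1. A set $X$ is $T$-closed if and only if $|B_j\cap X|=\rho(X)$ for all $j\in T$. Equivalently, $u_T(X)=|T|\rho(X)$.
2. We have $p\leadsto_Tq$ if and only if $u_T+\mathbf e_p-\mathbf e_q$ is a sum of $|T|$ bases.

*Proof.* No arc of colour $j$ leaves $X$ exactly when $X$ contains the fundamental circuit, with respect to $B_j$, of every element of $X\setminus B_j$. This says that $B_j\cap X$ spans $X$, which gives (1).

The vector in (2) lies in $|T|P$ exactly when no set $X$ with $u_T(X)=|T|\rho(X)$ contains $p$ and omits $q$. Now apply (1) and (E1). ∎

A *rearrangement of $T$* replaces $(B_j)_{j\in T}$ by a tuple of bases with the same sum, and keeps the other bases. By Lemma 1, it preserves the relation $\leadsto_U$ for every $U\supseteq T$. It also preserves every arc whose colour is not in $T$.

We say that a rearrangement leaves a set $Z$ *untouched* if it changes none of the sets $B_j\cap Z$ and none of the coloured arcs with both ends in $Z$.

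The *layers* of a chain $\emptyset=X_0\subset X_1\subset\dots\subset X_s=E$ are the sets $L_i=X_i\setminus X_{i-1}$. The layer $L_i$ carries the minor $M_i=(M|X_i)/X_{i-1}$. The *rank of the layer* is the rank of $M_i$.

**Lemma 2.** Suppose that every $X_i$ is $T$-closed.

1. For each $j\in T$, the set $B_j\cap L_i$ is a basis of $M_i$. Its arcs in $M_i$ are exactly the arcs of colour $j$ with both ends in $L_i$.
2. In each layer, independently, replace $(B_j\cap L_i)_{j\in T}$ by a tuple of bases of $M_i$ with the same sum. Taking unions over the layers gives a rearrangement of $T$. Every layer whose tuple was kept is untouched.

*Proof.* By the definitions of restriction and contraction, a set $B$ is a basis of $M$ with $|B\cap X_i|=\rho(X_i)$ for all $i$ if and only if each $B\cap L_i$ is a basis of $M_i$.

Apply this to $B_j$ and to $B_j-f+e$ with $e,f\in L_i$. These two sets meet each member of the chain in the same number of elements, so (1) follows. The same equivalence shows that the unions in (2) are bases. The last assertion follows from (1), applied before and after the rearrangement. ∎

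Our results all follow from a bound on the following quantity.

**Definition.** Let $c(r)$ be the least positive integer $c$ with this property: for every matroid of rank at most $r$, every tuple of $k$ bases and every pair $p\leadsto_{[k]}q$, some rearrangement of $[k]$ has a path from $p$ to $q$ that uses at most $c$ colours.

The function $c$ is nondecreasing, and $c(0)=1$. The next lemma shows that it is finite.

**Lemma 3.** We have $c(r)\le r$ for $r\ge1$.

*Proof.* Let $p\leadsto_{[k]}q$ with $p\ne q$. Then $p$ is not a loop, and $q\in B_j$ for some $j$. Let $Z_C$ be the set reachable from $p$ in $D_C$. Start with $C=\{j\}$, so that $\rho(Z_C)\ge|C|$.

Suppose $q\notin Z_C$, and let $F$ be the flat spanned by $Z_C$. Since $B_j\cap Z_C$ spans $F$ and $q\in B_j\setminus Z_C$, we have $q\notin F$. Thus $F$ is not $[k]$-closed, and some colour $l$ satisfies $|B_l\cap F|<\rho(F)$.

The set $Z_{C+l}$ contains $Z_C$ and is spanned by its intersection with $B_l$. It therefore cannot lie in $F$, so $\rho(Z_{C+l})>\rho(Z_C)$. Replace $C$ by $C+l$ and repeat. The process ends with $q\in Z_C$ and $|C|\le\rho(Z_C)\le r$. ∎

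**Lemma 4 (independent normalization).** Take a chain of $T$-closed sets and a set $A\subseteq T$ with $|A|\ge c(m)$. Select any collection of layers of rank at most $m$. In each selected layer $L$, choose a path in $D_T[L]$, from $p_L$ to $q_L$ say.

Then there is a rearrangement of $T$ after which, for every selected $L$, the digraph $D_A[L]$ has a path from $p_L$ to $q_L$. Each unselected layer is untouched.

*Proof.* In the minor on each selected layer, use the definition of $c(m)$ to obtain a path with at most $c(m)$ colours. Permute the colours of $T$ within that layer so that the colours used lie in $A$. Combine the layers by Lemma 2. ∎

## 3. From paths to generators

**Proposition 5.** If $M$ has rank $r$, then $I_M$ is generated in degree at most $c(r)+1$.

*Proof.* Put $c=c(r)$ and let $k\ge c+2$. Fix a sum $u$ of $k$ bases. Its *fibre* is the set of monomials $y_{B_1}\cdots y_{B_k}$ with $\sum B_j=u$.

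The degree $k$ part of $I_M$ is spanned by differences of monomials in the same fibre. If two such monomials share a variable, their difference is that variable times an element of $I_M$ of degree $k-1$. So it suffices to show that each fibre is connected under the relation of sharing a variable.

Consider the polytope
$$\Pi=P\cap\bigl(u-(k-1)P\bigr)\subseteq[0,1]^E.$$
By (E1) and (E2), its vertices are exactly the bases $B$ for which $y_B$ divides a monomial of the fibre. The graph of a polytope is connected. It therefore suffices to prove the following.

> If $B$ and $B'$ are adjacent vertices of $\Pi$, then $R=u-B$ and $R'=u-B'$ have decompositions into $k-1$ bases with a basis in common.

We first describe the edge. This description is well known (compare [FT]). Let $z=(B+B')/2$, and set
$$\mathcal L=\{X:(u-z)(X)=(k-1)\rho(X)\},\qquad \mathcal L'=\{X:z(X)=\rho(X)\}.$$
Both families contain $\emptyset$ and $E$. By submodularity, both are closed under union and intersection.

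Choose a maximal chain $(X_i)$ in $\mathcal L$, with layers $L_i$. Every $Y\in\mathcal L$ is a union of layers, because $X_{i-1}\cup(Y\cap X_i)$ belongs to $\mathcal L$ and so equals $X_{i-1}$ or $X_i$. Choose layers $L'_j$ for $\mathcal L'$ in the same way. The direction space of the edge is then
$$\{x: x(L_i)=0\text{ and }x(L'_j)=0\text{ for all }i,j\}.$$

Form the bipartite multigraph with vertices $L_i$ and $L'_j$, in which each $e\in E$ joins the two layers containing it. The space above is the kernel of its incidence matrix. This kernel has dimension one, so it is spanned by the alternating $\pm1$ vector of a cycle. The vector $R'-R=B-B'$ has entries in $\{0,\pm1\}$ and hence equals that vector up to sign. Consequently, **on each layer $L_i$ the vector $R'-R$ is either zero or of the form $\mathbf e_{p_i}-\mathbf e_{q_i}$.**

Both $R$ and $R'$ lie in $(k-1)P$, and their average is $u-z$. Thus
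$$R(X_i)=R'(X_i)=(k-1)\rho(X_i)\quad\text{for all }i.$$
By (E1) and Lemmas 1 and 2, the restrictions of $R$ and $R'$ to $L_i$ are sums of $k-1$ bases of $M_i$. Take any decomposition of $R$. Lemma 1(2), applied in $M_i$, gives a path from $p_i$ to $q_i$ inside each layer on which $R$ and $R'$ differ.

By Lemma 4, we may choose the decomposition of $R$ so that all these paths use only the colours $1,\dots,c$. In each such layer, Lemma 1(2) lets us replace the first $c$ bases by bases whose sum is larger by $\mathbf e_{p_i}-\mathbf e_{q_i}$. Taking unions over the layers gives a decomposition of $R'$. Since $k-1>c$, the last basis is common to the two decompositions. ∎

## 4. Routing with few colours

**Lemma 6.** Let $A\subseteq T\subseteq U$ be sets of colours, and suppose $p\leadsto_Uq$. Let $X$ be the set reachable from $p$ in $D_T$, and put $A^+=A\cup(U\setminus T)$.

1. If $|A|\ge c(r-\rho(X))$, there is a rearrangement of $T$ that leaves $X$ untouched and after which $w\leadsto_{A^+}q$ for some $w\in X$.
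2. If $|A|\ge c(r)$, there is a rearrangement of $T$ after which $p\leadsto_{A^+}q$.

*Proof.* Call an arc *foreign* if its colour lies in $U\setminus T$. Let $Y_t$ be the set reachable from $p$ in $D_U$ using at most $t$ foreign arcs, and put $Y_{-1}=\emptyset$. These sets are $T$-closed, and $Y_0=X$.

Take a path from $p$ to $q$ with the minimum number $s$ of foreign arcs. Deleting these arcs leaves segments $Q_0,\dots,Q_s$ in $D_T$. By minimality, $Q_t$ lies in the layer $Y_t\setminus Y_{t-1}$. For $t\ge1$, this layer has rank at most $r-\rho(X)$.

For (1), apply Lemma 4 to $Q_1,\dots,Q_s$, and let $w$ be the last vertex of $Q_0$. For (2), apply it to all the segments. In both cases the foreign arcs are unchanged. ∎

By a *component* of $D_T$ we mean a strongly connected component. The components are partially ordered by reachability. Listing them with sinks first shows that they are the layers of a chain of $T$-closed sets. So for a component $K$, the number $|B_j\cap K|$ is the same for all $j\in T$. It is the rank of that layer, and we call it the *rank of the component*.

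**Lemma 7.** Let $K\ne K'$ be components of $D_T$ such that $K$ reaches $K'$ and no component lies strictly between them. Then there is an arc from $K$ to $K'$ of every colour $i\in T$.

*Proof.* Let $Y$ be the set reachable from $K$ in $D_T$, and let $Z=Y\setminus K'$. By hypothesis, every arc of $D_T$ leaving $Z$ goes from $K$ to $K'$.

If none of these arcs has colour $i$, then $|B_i\cap Z|=\rho(Z)$. Since $Z$ is a union of components, $|B_j\cap Z|=|B_i\cap Z|$ for all $j\in T$. So $Z$ is $T$-closed by Lemma 1. This is impossible, because $K$ reaches $K'$. ∎

For the rest of this section and the next, fix $m\ge1$, put
$$h=c(m),$$
and assume $r\le 2m+1$. Call a component *small* if its rank is at most $m$, and *large* otherwise. Each $D_T$ has at most one large component.

**Lemma 8.** Let $A\subseteq T\subseteq U$ with $|A|=h+1$, and suppose $p\leadsto_Uq$. There is a rearrangement of $T$ after which $p$ reaches either $q$ or the large component of $D_T$, using only colours in $A\cup(U\setminus T)$. The large component, if it exists, is untouched.

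*Proof.* Fix $i\in A$. Let $H$ be the digraph whose vertices are the components of $D_T$, and whose arcs come from the arcs with colours in $(U\setminus T)\cup\{i\}$.

If one component reaches another in $D_T$, they are joined by a sequence of cover relations. By Lemma 7, the first then reaches the second in $H$. Hence the component of $p$ reaches the component of $q$ in $H$.

Choose a shortest path in $H$ from the component of $p$ to a component that is large or contains $q$. Represent its arcs by arcs of $D_U$ with colours in $(U\setminus T)\cup\{i\}$. Each small component $K$ on this path has an entry vertex $p_K$ and an exit vertex $q_K$. The first entry is $p$, and if the last component is small, its exit is $q$. There is a path from $p_K$ to $q_K$ in $D_T[K]$.

Apply Lemma 6(2) in the minor on $K$, with the three colour sets
$$A-i\ \subseteq\ T-i\ \subseteq\ T.$$
This is allowed because the minor has rank at most $m$ and $|A-i|=h$. We obtain a path from $p_K$ to $q_K$ with colours in $A$, without changing $B_i\cap K$.

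Combine these rearrangements by Lemma 2. The basis $B_i$ and the bases with colours outside $T$ are unchanged. So the chosen arcs between components survive, and we obtain the required path. ∎

## 5. Halving the rank

**Proposition 9.** We have $c(2m+1)\le c(m)+4$ for all $m\ge1$.

*Proof.* Suppose that $p\leadsto_{[k]}q$ and $k\ge h+5$. We show that, after a rearrangement, some path from $p$ to $q$ avoids a colour. The proposition then follows by setting that basis aside and repeating the argument with the others.

Assume the contrary:

> $(*)$ After every rearrangement of $[k]$, every path from $p$ to $q$ uses all $k$ colours.

Put $S=\{4,\dots,k\}$, and choose $A\subseteq S$ with $|A|=h+1$.

**Step 1: a core.** Apply Lemma 8 to $A\subseteq S\subseteq[k]$. Since $|A|+3<k$, assumption $(*)$ excludes the outcome in which $p$ reaches $q$. So $D_S$ has a large component $\Gamma$, and $p\leadsto_{[k]}\Gamma$.

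Every later rearrangement will leave $\Gamma$ untouched. Thus $D_S[\Gamma]$ stays strongly connected, and $|B_j\cap\Gamma|\ge m+1$ for all $j\in S$. For any $T\supseteq S$, this has two consequences.

* **(a)** The set $\Gamma$ lies in the unique large component of $D_T$.
* **(b)** A $T$-closed set $X$ either contains $\Gamma$ or is disjoint from it. In the first case $r-\rho(X)\le m$. In the second case $\rho(X)\le m$.

For the inequalities in (b), use $\rho(X)=|B_j\cap X|$ for $j\in S$, together with $r\le2m+1$.

**Step 2: reaching the core with fewer colours.**

*Claim.* Let $i,j\notin S$ be distinct colours, let $U\supseteq S\cup\{i,j\}$, and suppose $p\leadsto_U\Gamma$. There is a rearrangement of $U$, leaving $\Gamma$ untouched, after which $p\leadsto_{U-i}\Gamma$ or $p\leadsto_{U-j}\Gamma$.

To prove the claim, let $\Gamma'\supseteq\Gamma$ be the large component of $D_{U-i}$. Apply Lemma 8 to $A\subseteq U-i\subseteq U$, with a target vertex in $\Gamma$. This leaves $\Gamma'$ untouched. Afterwards some $w\in\Gamma'$ satisfies
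$$p\leadsto_{A+i}w\qquad\text{and}\qquad w\leadsto_{U-i}\Gamma .$$

Let $F$ be the set now reachable from $p$ in $D_{U-j}$. It contains $w$. If it contains $\Gamma$, the claim holds. Otherwise (b) gives $F\cap\Gamma=\emptyset$ and $\rho(F)\le m$.

Take a path from $w$ to $\Gamma$ in $D_{U-i}$, and let $z$ be its last vertex in $F$. The next arc has colour $j$, because $F$ is $(U-j)$-closed. All later arcs have both ends in $E\setminus F$.

There is a path from $p$ to $z$ in $D_{U-j}[F]$. Apply Lemma 4 to the colours $U-j$ and the chain $\emptyset\subset F\subset E$, selecting only the layer $F$. Afterwards $p\leadsto_A z$. The arcs of colour $j$ are unchanged, and the set $E\setminus F\supseteq\Gamma$ is untouched. So the path from $z$ to $\Gamma$ survives, and $p\leadsto_{U-i}\Gamma$. This proves the claim.

Apply the claim with $U=[k]$ and $\{i,j\}=\{1,2\}$. After interchanging the names of these two colours if necessary, $p\leadsto_{[k]-1}\Gamma$. Apply it again with $U=[k]-1$ and $\{i,j\}=\{2,3\}$. After another renaming,
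$$p\leadsto_{[k]\setminus\{1,2\}}\Gamma. \tag{1}$$

**Step 3: reaching $q$.** Let $X$ be the set reachable from $p$ in $D_{[k]-1}$. It contains $\Gamma$ and a path witnessing (1). By (b), $r-\rho(X)\le m$.

Apply Lemma 6(1) to $A\subseteq[k]-1\subseteq[k]$. The set $X$ is untouched, so (1) still holds. We obtain $w\in X$ with
$$p\leadsto_{[k]-1}w\qquad\text{and}\qquad w\leadsto_{A+1}q .$$

Let $W=\{v:v\leadsto_{[k]-2}q\}$. Then $w\in W$, and $p\notin W$ by $(*)$. The set $G=E\setminus W$ is $([k]-2)$-closed and contains $p$. By (1), it contains $\Gamma$. By (b), the layer $W$ of the chain $\emptyset\subset G\subset E$ has rank at most $m$.

Take a path from $p$ to $w$ in $D_{[k]-1}$, and let $z$ be its first vertex in $W$. The arc entering $z$ has colour $2$, and all earlier arcs have both ends in $G$. By the definition of $W$, there is a path from $z$ to $q$ in $D_{[k]-2}[W]$.

Apply Lemma 4 to the colours $[k]-2$, selecting only the layer $W$. Afterwards $z\leadsto_Aq$. The set $G$ is untouched and the arcs of colour $2$ are unchanged, so the path from $p$ to $z$ survives. Hence $p\leadsto_{[k]-1}q$, contradicting $(*)$. ∎

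**Corollary 10.** We have $c(r)\le4\lfloor\log_2r\rfloor-1$ for $r\ge2$.

*Proof.* Lemma 3 gives $c(3)\le3$. By Proposition 9 and induction, $c(2^{t+1}-1)\le4t-1$ for all $t\ge1$. Take $t=\lfloor\log_2r\rfloor$. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** Complementing bases identifies $I_M$ with the toric ideal of the dual matroid. So we may assume $r=d$. Now apply Proposition 5 and Corollary 10. ∎

**Proof of Theorem B.** Take a partition of $E-x$ into $k$ bases, with sum $u$. The vector $u+\mathbf e_x-\mathbf e_y$ is the indicator vector of $E-y$, so $x\leadsto_{[k]}y$ by Lemma 1.

After a rearrangement, $x\leadsto_Ty$ for some $T$ with $|T|\le c(r)$. By Lemma 1, we can replace the bases indexed by $T$ with bases summing to $u_T+\mathbf e_x-\mathbf e_y$. This gives a partition of $E-y$ and keeps all the other bases. Corollary 10 gives the stated bound. ∎

**Proof of Corollary C.** We use a standard fact [FT, Sch]. For $v\in Q$, the intersection
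$$Q_v=Q\cap\{x:\lfloor v\rfloor\le x\le\lceil v\rceil\}$$
is a lattice translate of a matroid base polytope.

Suppose two lattice points $x,y$ of $Q$ differ by at least $2$ in some coordinate. By (E1), $x+y=x'+y'$ for lattice points $x',y'$ of $Q_{(x+y)/2}$. Replacing $x,y$ by $x',y'$ is a quadratic move, and it strictly decreases the sum of squared norms.

Repeating this turns any $k$-tuple with sum $u$ into one whose members differ pairwise by at most $1$ in each coordinate. All its members then lie in $Q_{u/k}$. So, modulo quadrics, every binomial of the toric ideal of $Q$ comes from some $Q_v$.

The matroid of $Q_v$ has rank at most $n$ once its loops and coloops are removed. Indeed, a connected matroid on $s\ge2$ elements has rank at most $s-1$, which is the dimension of its base polytope, and both quantities add under direct sums. Theorem A gives the first assertion.

The second assertion follows by the argument of [La, Cor. 3.4]. By (E1) applied to the polytopes $Q_v$, each lattice point of $\ell Q$ is the sum of a group of $\ell$ lattice points of $Q$. Swapping points between two groups is a quadratic move for $\ell Q$, so the points can be regrouped arbitrarily. By the first assertion, any two tuples of lattice points of $Q$ with the same length and sum are connected by moves involving at most $2\ell$ points. After regrouping, each such move takes place within two groups. It is therefore quadratic for $\ell Q$. ∎

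**Proof of Theorem D.** First consider a tuple of exactly $k_0$ bases, with sum $u$, and let $p\leadsto_{[k_0]} q$ with $p\neq q$. Replace each element $e$ by $(u+\mathbf e_p)_e$ parallel copies, deleting it if this number is zero. Let $x$ be a copy of $p$ and $y$ a copy of $q$.

By Lemma 1, the common-basis conjecture applies to this matroid. It gives a basis $B$ such that $u-B$ and $u-B+\mathbf e_p-\mathbf e_q$ are both sums of $k_0-1$ bases. So, after a rearrangement, $p$ reaches $q$ using at most $k_0-1$ colours.

Now let $k\ge k_0$ and $p\leadsto_{[k]}q$. Choose $A\subset T\subseteq[k]$ with $|A|=k_0-1$ and $|T|=k_0$. Repeat the proof of Lemma 6(2), using the preceding paragraph in each layer in place of the definition of $c$. The resulting path avoids the colour in $T\setminus A$.

Iterating gives $c(r)\le k_0-1$ for every $r$. Proposition 5 completes the proof. ∎
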